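# Quasirandom Geometric Graphs and Their Computational Convergence to Erdős–Rényi

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask when an efficient algorithm can distinguish a random geometric graph from $\mathsf G(n,p)$. Assuming the subexponential hardness of Learning With Errors (LWE), we prove two results on the sphere $\mathbb S^{d-1}$.

1. *An exponential gap.* The graph that joins $x,y$ when $\sin(2\pi d^{3/2}\langle x,y\rangle)>0$ is statistically distinguishable from $\mathsf G(n,1/2)$ once $n\ge Cd\log d$. Every test needs size $2^{d^{\Omega(1)}}$.
2. *A criterion for all connections.* Take any connection of polynomially bounded variation, observed through polynomial noise. It can be detected in quasi-polynomial time if and only if counting signed 4-cycles detects it in quasi-polynomial time. The deciding quantity is the spectral norm of the centered connection.

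Under a sparse-secret form of LWE, we prove a similar result for all symmetric connections on the hypercube. We also show unconditionally that the statistical-computational gap proposed by Bangachev and Bresler for typical Cayley graphs holds against all polynomial-size circuits.

## 1 Introduction

Draw $x_1,\dots,x_n$ independently and uniformly from $\mathbb S^{d-1}$, and put $t_{ij}=\sqrt d\,\langle x_i,x_j\rangle$. A *connection* is a function $\sigma:[-\sqrt d,\sqrt d]\to[0,1]$. Given the latent vectors, the graph $\mathsf{RGG}(n,d,\sigma)$ contains each edge $ij$ independently with probability $\sigma(t_{ij})$. With $p=\mathbf E\,\sigma(t_{12})$, the detection problem is
$$H_0:G\sim\mathsf G(n,p)\qquad\text{versus}\qquad H_1:G\sim\mathsf{RGG}(n,d,\sigma).$$
It raises two questions.

1. *Statistical:* when does some test succeed?
2. *Computational:* when does an efficient test succeed?

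This paper is about the second. A *test* is a Boolean circuit, and its *advantage* is the absolute difference between its acceptance probabilities under the two hypotheses.

### 1.1 Prior Work

**1. Statistical thresholds.** For hard thresholds, Bubeck, Ding, Eldan and Rácz [BDER16] conjectured that signed triangles are an optimal test. After progress in [LMSY22, HMS26], this is known for all polynomial average degrees [DMSWX26]. Mao, Wu and Xu [MWX26] treat smooth connections, and Luo [Luo26] shows that triangles are not optimal for all connections.

**2. Evidence for gaps.** Bangachev and Bresler [BB23] introduced random algebraic graphs and observed that the geometric models studied until then showed no statistical-computational gap. They gave low-degree evidence for an exponential gap in typical Cayley graphs. They asked for explicit examples and for hardness against other algorithms, in particular arithmetic ones. Low-degree gaps are also known when geometry is planted on a subset of the vertices [BLY26, SOH26]. Low-degree evidence can be misleading [BHJK25]. To our knowledge, no lower bound from a standard assumption was known for the problem above.

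**3. Lattices.** Continuous LWE was introduced in [BRST21] and derived from LWE in [GVV22]. It implies hardness of learning a periodic function of one linear form [SZB21]. We borrow from [GVV22] the lifting of torus samples to Gaussian samples. Our hybrid over vertices is the one used for pseudorandom synthesizers [NR99, BPR12]. The new step is to reach connections with no periodicity: we show that spectral quasirandomness alone makes a connection a mixture of high frequencies, and we simulate all of these from one LWE secret.

### 1.2 Our Results on The Sphere

Assumptions A, A′ and B are stated in Section 2.1. We begin with an explicit, noiseless example.

**Theorem 1.1.** Let $\sigma(t)=\mathbb 1[\sin(2\pi dt)>0]$, so that $p=1/2$.

(a) If $n\ge Cd\log d$, then $\mathsf{TV}(\mathsf{RGG}(n,d,\sigma),\mathsf G(n,1/2))=1-o(1)$.

(b) Under Assumption A′ there is $c>0$ such that, for large $d$ and all $n\le2^{d^c}$, no test of size $2^{d^c}$ has advantage $2^{-d^c}$.

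For general connections we need three pieces of notation.

- $\lambda(\sigma)$ is the operator norm on $L^2(\mathbb S^{d-1})$ of the kernel $\sigma(\sqrt d\langle x,y\rangle)-p$.
- $\mathsf{Fl}(\sigma)$ is the total variation of the function $\sigma$, called its *fluctuation* in [BB23].
- $\sigma_\rho=p+\rho(\sigma-p)$ is the noisy connection, in which each edge is resampled from $\mathsf{Bernoulli}(p)$ with probability $1-\rho$.

**Theorem 1.2 (Main theorem).** Under Assumption A there are constants $c,\ell_0>0$ with the following property. Let $\sigma$ be any connection, let $F=\mathsf{Fl}(\sigma)+2$, and let $\ell\in[\ell_0,d/16]$ be an integer. Suppose that
$$\lambda(\sigma)\le d^{-(150\ell)^2},\qquad n,d,F\le2^{\ell^c},\qquad \rho\le\frac{\min(p,1-p)}{4\ell\sqrt F}.$$
Then no test of size $2^{\ell^c}$ distinguishes $\mathsf{RGG}(n,d,\sigma_\rho)$ from $\mathsf G(n,p)$ with advantage $2^{-\ell^c}$.

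In the other direction, signed 4-cycles succeed once $n\gg(\rho\lambda)^{-8}$. This gives a dichotomy. Here "quasi-polynomial" means $2^{(\log d)^{O(1)}}$.

**Corollary 1.3.** Let $\sigma=\sigma_d$ be a sequence of connections with $\mathsf{Fl}(\sigma)$ and $1/\min(p,1-p)$ at most $d^{O(1)}$. Under Assumption A, the following are equivalent.

(i) $1/\lambda(\sigma)$ is at most quasi-polynomial.

(ii) For every $\rho=d^{-O(1)}$, signed 4-cycles detect $\sigma_\rho$ at some quasi-polynomial $n$.

(iii) For every $\rho=d^{-O(1)}$, some test of quasi-polynomial size has advantage $\Omega(1)$ at some quasi-polynomial $n$.

If in addition $\mathbf{Var}\,\sigma\ge d^{-O(1)}$, then detection is statistically possible at polynomial $n$ (Proposition 7.2). So every such connection that violates (i) has a superpolynomial gap. Theorem 1.2 does need the noise; we return to this in Section 8.

### 1.3 Our Results on The Hypercube

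In the main model of [BB23], the latent vectors are uniform on the Boolean hypercube. A *symmetric* connection is a function of their Hamming distance. The spectral norm is now $\lambda(\sigma)=\max_{S\ne\emptyset}|\widehat\sigma(S)|$.

**Theorem 1.4.** Under Assumption B there is a constant $C$ with the following property. Let $\sigma$ be any sequence of symmetric connections with $\lambda(\sigma)\le2^{-(\log_2d)^C}$, and let $\rho\le\min(p,1-p)/(3d^{3/2})$. For $n\le d^{O(1)}$, every test of size $d^{O(1)}$ has advantage $d^{-\omega(1)}$ against $\sigma_\rho$.

### 1.4 Our Results on Typical Connections

For typical connections, no assumption and no noise are needed. Let $\mathcal G$ be a finite group. Form $A\subseteq\mathcal G$ by including each set $\{g,g^{-1}\}$ independently with probability $p$, and join latent elements $x,y$ when $xy^{-1}\in A$.

**Theorem 1.5.** Let $s\ge n^2$. With probability at least $1-2^{-s}$ over $A$, every circuit of size $s$ has advantage $O\big(ns\sqrt{\log s/|\mathcal G|}\big)$. The circuit may depend on $A$, and may have gates for membership in $A$ and for the group operations.

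At $p=1/2$, detection is statistically possible up to $|\mathcal G|=2^{\Omega(n)}$ [BB23]. Thus the proposed gap holds throughout $n^{\omega(1)}\le|\mathcal G|\le2^{cn}$, and arithmetic algorithms cannot close it.

## 2 Notation and Preliminaries

We write $\mathbb T=\mathbb R/\mathbb Z$ and $\mathrm e(z)=e^{2\pi iz}$. The letters $C,C_0,C_1$ denote absolute constants.

### 2.1 Learning With Errors

An LWE sample with secret $s\in\mathbb Z^\ell$ and noise level $\alpha$ is a pair
$$(a,b),\qquad a\sim\mathsf{Unif}(\mathbb T^\ell),\quad b=\langle a,s\rangle+\zeta\bmod1,\quad\zeta\sim\mathcal N(0,\alpha^2).$$
In a *null* sample, $b$ is uniform and independent of $a$. A circuit must distinguish independent samples with a common secret from null samples. It may read as many samples as its size allows.

**Assumption A.** There is $c_0\in(0,1)$ such that, for large $\ell$, $s$ uniform in $\{\pm1\}^\ell$ and $\alpha=1/10$, no circuit of size $2^{\ell^{c_0}}$ has advantage $2^{-\ell^{c_0}}$.

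**Assumption A′.** The same holds with $\alpha=2^{-\ell^{c_0}}$.

These are forms of the standard subexponential LWE assumption. See [Reg09] for the reduction from worst-case lattice problems, [Mic18] for binary secrets, and [GVV22] for continuous samples. We use the assumptions only as stated. The next one is less standard. It is the LWE analogue of the hardness of sparse parities with noise, and is used only in Section 5.

**Assumption B.** There is an integer $\kappa\ge3$ such that the following holds for every $C$ and all large $k$. If $\ell=k^\kappa$, $\alpha=1/10$, and $s$ is uniform among vectors in $\{0,1\}^\ell$ of weight $k$, then no circuit of size $2^{Ck}$ has advantage $2^{-Ck}$.

We describe reductions in exact arithmetic and with random coins. They use only elementary functions and one-dimensional sampling. Polynomially many bits of precision change each output law by at most $e^{-\ell}$, and the coins can be fixed by averaging.

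### 2.2 Harmonic Analysis on the Sphere

The variable $t=\sqrt d\langle x,y\rangle$ has density
$$w(t)=c_d(1-t^2/d)^{\nu},\qquad \nu=(d-3)/2,\qquad c_d\in[1/4,1/2].$$
Its moments satisfy $\mathbf Et^{2j}\le(2j-1)!!$, so $\mathbf P[|t|>T]\le2e^{-T^2/2}$. The norms $\|\cdot\|_q$ are taken under $w$.

Put $g=\sigma-p$. By the Funk–Hecke formula, the kernel $g$ acts on spherical harmonics of degree $j$ by a scalar $\lambda_j$, with multiplicity $N_j\le d^j$. The coefficient of $g$ on the $j$-th orthonormal polynomial of $w$ is $\sqrt{N_j}\lambda_j$. By Cauchy–Schwarz, every polynomial $P$ of degree less than $D$ therefore satisfies
$$|\mathbf E[g(t)P(t)]|\le\lambda(\sigma)\,d^{D/2}\,\|P\|_2.\tag{1}$$

## 3 The Main Theorem On Computational Indistinguishability

The proof of Theorem 1.2 has four steps.

1. In Section 3.1, we write $\sigma-p$ as a mixture of high-frequency cosines, up to an exponentially small error.
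2. In Section 3.2, we reduce the graph to one row of its adjacency matrix.
3. In Section 3.3, we produce any high frequency from LWE samples without changing the secret.
4. In Section 3.4, we combine these steps.

### 3.1 Splitting into High Frequencies

**Proposition 3.1.** Let $\ell\le d/16$ be a sufficiently large integer with $\lambda(\sigma)\le d^{-(150\ell)^2}$, and put $B=Fe^\ell$. There are a number $0\le W\le\sqrt F\log_2B$ and a random pair $(\xi,\psi)\in[\ell,B]\times\mathbb T$ such that
$$\mathbf E_t\Big|g(t)-W\,\mathbf E_{\xi,\psi}\cos2\pi(\xi t+\psi)\Big|\le Ce^{-\ell}.$$

*Proof.* Inequality (1) controls integrals against the weight $w$, while frequencies refer to Lebesgue measure. We pass between the two with a cutoff function equal to $w$ times a polynomial.

**The cutoff.** Let $r=8\ell$ and $u=t^2/d$. Define
$$Q(t)=c_d^{-1}\sum_{j=0}^r\binom{\nu+j-1}{j}u^j,\qquad\phi=wQ.$$
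Then $\phi(t)=\mathbf P[X\le r]$, where $X$ is negative binomial with generating function $\big(\frac{1-u}{1-uz}\big)^\nu$. Differentiating and telescoping gives
$$\frac{d\phi}{du}=-(\nu+r)\binom{\nu+r-1}{r}u^r(1-u)^{\nu-1}.$$
So $\phi$ decreases from $1$ at the origin to $0$ at $\pm\sqrt d$.

If $t^2\le r/4$, then $u\le1/8$ and
$$1-\phi(t)\le2^{-r}\,\mathbf E2^X\le2^{-r}e^{2u\nu}\le2^{-r}e^{r/4}.$$
Together with the tail bound for $t$, this gives $\mathbf E[1-\phi(t)]\le3e^{-\ell}$.

Let $h=g\phi$, extended by zero to $\mathbb R$. Then $|h|\le1$, the total variation of $h$ is at most $F$, and
$$\mathbf E|g-h|\le3e^{-\ell}.\tag{2}$$

**Low frequencies.** Since $\nu+r\le d$, we have $Q\le4\sum_{j\le r}t^{2j}/j!$. Also $\|t^{2j}\|_4\le(8j)^j$. Hence $\|Q\|_4\le e^{C_1\ell}$.

Fix $|\xi|\le\ell$ and put $k=10^4\ell^2$. Write $\mathrm e(-\xi t)=P(t)+R(t)$, where $P$ is the Taylor polynomial of degree less than $k$. Then $|R(t)|\le|2\pi\ell t|^k/k!$, so
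$$\|R\|_4\le\frac{(2\pi\ell)^k(4k)^{k/2}}{k!}\le\Big(\frac{4\pi e\ell}{\sqrt k}\Big)^k\le e^{-k}.$$
In particular $\|P\|_4\le2$. Now
$$\widehat h(\xi)=\int h(t)\,\mathrm e(-\xi t)\,dt=\mathbf E[gQP]+\mathbf E[gQR].$$
The polynomial $QP$ has degree less than $2k$, and $\lambda(\sigma)\le d^{-2k}$. By (1) and Hölder's inequality,
$$|\widehat h(\xi)|\le2d^{-k}e^{C_1\ell}+e^{C_1\ell-k}\le e^{-2\ell}\qquad(|\xi|\le\ell).\tag{3}$$

**High frequencies.** For $\delta>0$, the variation bound gives
$$\int|h(t+\delta)-h(t)|\,dt\le F\delta,\qquad\int|h(t+\delta)-h(t)|^2\,dt\le2F\delta.\tag{4}$$
Take $\delta=1/(4\Xi)$. On $\Xi\le|\xi|\le2\Xi$ we have $|\mathrm e(\xi\delta)-1|^2\ge2$. By Plancherel, the integral of $|\widehat h|^2$ over this range is at most $F/(4\Xi)$. By Cauchy–Schwarz, the integral of $|\widehat h|$ over it is at most $\sqrt F$. Summing over dyadic ranges,
$$\int_{\ell\le|\xi|\le B}|\widehat h(\xi)|\,d\xi\le\sqrt F\log_2B.\tag{5}$$

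**Conclusion.** Fix an even probability density $J$ with finite first moment and with $\widehat J$ supported in $[-1,1]$, for example a rescaling of $(\sin t/t)^4$. Put $J_B(t)=BJ(Bt)$. By (4) and $w\le1/2$,
$$\mathbf E|h-h*J_B|\le CF/B=Ce^{-\ell}.$$
By Fourier inversion,
$$h*J_B(t)=\int_{|\xi|\le B}\widehat h(\xi)\,\widehat J(\xi/B)\,\mathrm e(\xi t)\,d\xi.$$
By (3), the range $|\xi|\le\ell$ contributes at most $2\ell e^{-2\ell}$. Pairing $\xi$ with $-\xi$, the remaining integral has the form $W\,\mathbf E\cos2\pi(\xi t+\psi)$, where $W$ is at most the left side of (5). Combining with (2) completes the proof. ∎

### 3.2 From Graphs to Rows

The next lemma holds on both the sphere and the hypercube. Write $t(x,y)$ for the scaled inner product or the Hamming distance, respectively. Different pairs of vertices may use different connections.

**Lemma 3.2.** Let edge $ij$ be present with probability $\sigma_{ij}(t(x_i,x_j))$, and suppose that each edge can be sampled from $x_i,x_j$ by a circuit of size $M$. Suppose that a test of size $S$ distinguishes this graph from $\mathsf G(n,p)$ with advantage $\varepsilon$.

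Then there are an index $i$ and a circuit of size $S+O(n^2M)$ with the following property. Its input is $(x_j,y_j)_{j>i}$, with the $x_j$ independent and uniform. For a uniform or arbitrarily distributed hidden point $x_*$, it has advantage at least $\varepsilon/n$ in distinguishing
$$y_j\sim\mathsf{Bernoulli}\big(\sigma_{ij}(t(x_*,x_j))\big)\qquad\text{from}\qquad y_j\sim\mathsf{Bernoulli}(p).$$

*Proof.* In the $i$-th hybrid, all edges meeting $\{1,\dots,i\}$ are independent $\mathsf{Bernoulli}(p)$ variables, and the other edges follow the model. The test has advantage at least $\varepsilon/n$ between hybrids $i-1$ and $i$ for some $i$.

The new circuit draws the edges meeting $\{1,\dots,i-1\}$ at random and sets $G_{ij}=y_j$ for $j>i$. It samples the remaining edges from the $x_j$ and runs the test.

With independent labels, the test sees hybrid $i$. Otherwise it sees hybrid $i-1$ conditioned on $x_i=x_*$. This conditioning does not change the law of the graph, because the isometries of the latent space act transitively and preserve the uniform measure. ∎

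### 3.3 One Secret, All Frequencies

For $s\in\{\pm1\}^\ell$, let $x_s=(s/\sqrt\ell,0,\dots,0)\in\mathbb S^{d-1}$. This point does not depend on the frequency below, which is what allows us to mix frequencies.

**Lemma 3.3.** Let $\ell\le d/2$ be sufficiently large and let $\ell\le\xi\le B$. A circuit of size $(d\log B)^{O(1)}$ maps $O(\ell)$ samples to a pair $(x,b)\in\mathbb S^{d-1}\times\mathbb T$ with the following law, up to total variation $O(e^{-\ell})$. The point $x$ is uniform, and:

- for LWE samples with secret $s$, $b=\xi\,t(x_s,x)+\zeta$ with $\zeta\sim\mathcal N(0,\alpha^2)$ independent of $x$;
- for null samples, $b$ is uniform and independent of $x$.

*Proof.* Let $\tau=\xi/\sqrt\ell\ge\sqrt\ell$, and take a sample $(a,b)$. For each coordinate $r$, choose $z_r\in(a_r+\mathbb Z)/\tau$ with probability proportional to $e^{-z_r^2/2}$. This can be done by rejection sampling from the points with $|z_r|\le\ell$, with negligible error.

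By Poisson summation, the density of $z_r$ is the standard Gaussian density divided by
$$\sum_{m\in\mathbb Z}e^{-2\pi^2\tau^2m^2}\,\mathrm e(m\tau z_r)=1+O(e^{-2\pi^2\ell}).$$
So $z$ is within $O(\ell e^{-2\pi^2\ell})$ of $\mathcal N(0,I_\ell)$. Since $a=\tau z\bmod1$ and $s$ is integral, an LWE sample satisfies
$$b=\xi\,\langle z,s\rangle/\sqrt\ell+\zeta,$$
with $\zeta$ independent of $z$. For a null sample, $b$ is uniform and independent of $z$.

Let $\chi_m$ be the chi-square density with $m$ degrees of freedom. A uniform point on the sphere of radius $\sqrt d$ is a Gaussian vector conditioned on its norm. So its first $\ell$ coordinates have density
$$f(z)=\frac{\chi_{d-\ell}(d-|z|^2)}{\chi_d(d)}$$
relative to $\mathcal N(0,I_\ell)$. We have $\max\chi_m=O(m^{-1/2})$ and $\chi_d(d)=\Omega(d^{-1/2})$, so $f\le C_0$.

Accept $z$ with probability $f(z)/C_0$, trying up to $\lceil C_0\ell\rceil$ fresh samples. All trials fail with probability $O(e^{-\ell})$. Acceptance depends only on $z$, so it preserves the conditional law of $b$. Append to the accepted $z$ a uniform vector in $\mathbb R^{d-\ell}$ of norm $\sqrt{d-|z|^2}$, and call the result $\sqrt d\,x$. Then $x$ is uniform and $t(x_s,x)=\langle z,s\rangle/\sqrt\ell$. ∎

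### 3.4 Putting It All Together

*Proof of Theorem 1.2.* Take $c=c_0/2$, and apply Proposition 3.1. For large $\ell$ we have $\log_2B\le2\ell$. With $\alpha=1/10$, the hypothesis on $\rho$ then gives
$$\beta:=\rho W e^{2\pi^2\alpha^2}\le\min(p,1-p).$$

Replace $\sigma_\rho$ by $p+\rho W\,\mathbf E_{\xi,\psi}\cos2\pi(\xi t+\psi)$. Coupling edge by edge, this changes the law of the graph by $O(n^2e^{-\ell})$ in total variation. The new graph can be sampled by drawing an independent pair $(\xi_{ij},\psi_{ij})$ for each $ij$ and using the connection
$$\sigma_{ij}(t)=p+\rho W\cos2\pi(\xi_{ij}t+\psi_{ij}).$$

Suppose that a test of size $2^{\ell^c}$ has advantage $\varepsilon$. By averaging, we can fix all the pairs $(\xi_{ij},\psi_{ij})$ so that its advantage is at least $\varepsilon-O(n^2e^{-\ell})$. We hard-wire these pairs. In particular, the reduction never evaluates $\sigma$.

Let $i$ be given by Lemma 3.2. For each $j>i$, apply Lemma 3.3 with frequency $\xi_{ij}$ to obtain $(x_j,b_j)$. Set $y_j=1$ with probability
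$$p+\beta\cos2\pi(b_j+\psi_{ij}).$$
For null samples, $y_j$ is $\mathsf{Bernoulli}(p)$ and independent of $x_j$. For LWE samples, $\mathbf E\,\mathrm e(\zeta)=e^{-2\pi^2\alpha^2}$, so
$$\mathbf P[y_j=1\mid x_j,s]=\sigma_{ij}(t(x_s,x_j)).$$

We obtain an LWE distinguisher of size $2^{O(\ell^c)}\le2^{\ell^{c_0}}$ and advantage at least $\varepsilon/n-O(ne^{-\ell})$. By Assumption A,
$$\varepsilon\le n2^{-\ell^{c_0}}+O(n^2e^{-\ell})<2^{-\ell^c}.\qquad∎$$

## 4 Applications of the Main Theorem

### 4.1 A Noiseless Connection

*Proof of Theorem 1.1.* Part (a) is Proposition 7.2 with $\rho=1$, $v=1/4$ and $F=O(d^{3/2})$.

For (b), let $\ell=\lfloor d/2\rfloor$, $\xi=d$ and $\alpha=2^{-\ell^{c_0}}$. Define
$$\widetilde\sigma(t)=\mathbf P_\zeta[\sin2\pi(\xi t+\zeta)>0].$$
Since $w$ is unimodal and at most $1/2$, the density of $\xi t\bmod1$ is at most $2$. Adding $\zeta$ therefore changes the sign of the sine with probability at most $8\alpha$. So the graphs for $\sigma$ and $\widetilde\sigma$ are within $O(n^2\alpha)$ in total variation.

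Apply Lemmas 3.2 and 3.3 to $\widetilde\sigma$, with labels $y_j=\mathbb 1[\sin2\pi b_j>0]$. By Assumption A′, when $n$ and the size of the test are at most $2^{d^{c_0/2}}$, the advantage is at most
$$n2^{-\ell^{c_0}}+O\big(n^2(\alpha+e^{-\ell})\big).$$
This proves (b) with $c=c_0/2$. ∎

### 4.2 The Dichotomy

*Proof of Corollary 1.3.* Proposition 7.1 shows that (i) implies (ii). Clearly (ii) implies (iii).

Suppose that (i) fails. Along a subsequence, $\log(1/\lambda)=(\log d)^{\omega(1)}$. We can then choose $\ell=(\log d)^{\omega(1)}$ with $\ell\le d/16$ and $\lambda\le d^{-(150\ell)^2}$. Take $\rho=\min(p,1-p)/(d\sqrt F)$. Since $2^{\ell^c}$ exceeds every quasi-polynomial, Theorem 1.2 shows that (iii) fails. ∎

**Remark 4.1.** Monotone connections with $v=\mathbf{Var}\,\sigma\ge d^{-O(1)}$ always satisfy (i). For independent copies $t,t'$ we have $\mathbf E|g(t)-g(t')|\ge2v$ and $\mathbf P[|t-t'|\le v]\le v$. Hence
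$$\sqrt d\,|\lambda_1|=\tfrac12\,\mathbf E\big[|g(t)-g(t')|\,|t-t'|\big]\ge v^2/2.$$
So a superpolynomial gap cannot occur for these connections.

### 4.3 Connections Without Low-Degree Terms

The following is the spherical version of a class of connections studied in [BB23].

**Corollary 4.2.** Under Assumption A there are constants $C,c>0$ such that the following holds for large $d$. Let $(\log d)^C\le k\le\sqrt d$. Suppose that $\sigma-p$ is orthogonal under $w$ to all polynomials of degree less than $k$, that $F\le d$, and that $\rho\le\min(p,1-p)/\sqrt{kF}$. For $n\le2^{k^c}$, no test of size $2^{k^c}$ has advantage $2^{-k^c}$ against $\sigma_\rho$.

*Proof.* We have $N_j\lambda_j^2\le1$ for all $j$. For $j\ge k$, we also have $N_j\ge\binom{d+k-2}{k}\ge d^{k/2}$. Hence $\lambda(\sigma)\le d^{-k/4}$. Apply Theorem 1.2 with $\ell=\lfloor\sqrt k/300\rfloor$. ∎

By the Hobby–Rice theorem [HR65], there is such a $\sigma$ with values in $\{0,1\}$, mean $1/2$ and at most $k$ jumps. With $k$ a large enough power of $\log d$, this gives an example with only polylogarithmic noise. It is statistically detectable at $n=d\cdot\mathrm{polylog}\,d$, while every test needs superpolynomial size.

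## 5 Symmetric Connections Over The Hypercube

We prove Theorem 1.4. Identify the hypercube with $\{0,1\}^d$. Regard $g=\sigma-p$ as a function of the Hamming distance $u\sim\mathsf{Bin}(d,1/2)$, extended by zero to $\mathbb Z$. Put $k=\lfloor\log_2d\rfloor$ and $\ell=k^\kappa$, and assume that $d$ is large.

There are now two frequencies to avoid: $0$, and the parity frequency $1/2$. Let
$$\Theta=\big\{\theta\in\mathbb T:\ \mathrm{dist}(\theta,\tfrac12\mathbb Z)>\ell/(10\sqrt d)\big\}.$$

### 5.1 Splitting into High Frequencies

**Proposition 5.1.** If $\lambda(\sigma)\le d^{-C\ell^3}$ for a large enough constant $C$, then there are $0\le W\le\sqrt{d+1}$ and a random pair $(\theta,\psi)\in\Theta\times\mathbb T$ such that
$$\mathbf E_u\big|g(u)-W\,\mathbf E_{\theta,\psi}\cos2\pi(\theta u+\psi)\big|\le2e^{-\ell}.$$

*Proof.* Let $m=\lfloor d/\ell^2\rfloor$ and $Y\sim\mathsf{Bin}(2m,1/2)$. Define
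$$T_\pm f(u)=\mathbf E\big[(\pm1)^{Y-m}f(u+Y-m)\big],\qquad T=T_++T_-.$$
The Fourier multiplier of $T$ is $\mu(\theta)=\cos^{2m}\pi\theta+\sin^{2m}\pi\theta\in[0,1]$.

Let $u'\sim\mathsf{Bin}(d-2m,1/2)$ and $K=\lfloor C\ell^3\rfloor$. By Parseval's identity on the hypercube and the symmetry of $g$,
$$\mathbf E\,|T_+g(u'+m)|^2=\sum_{S\cap[2m]=\emptyset}\widehat g(S)^2\le\lambda(\sigma)^2d^K+e^{-2mK/d}\le3e^{-C\ell}.$$
For $T_-$ the sum runs over $S\supseteq[2m]$, and taking complements gives the same bound.

Each integer $u$ with $|u-d/2|\le\sqrt{3\ell d}$ is taken by $u'+m$ with probability at least $e^{-C_1\ell}$. For large $C$, it follows that $|Tg(u)|\le e^{-3\ell}$ on this range. Everywhere else, $|Tg|\le2$.

Now write
$$g-(I-T)^\ell g=\sum_{j<\ell}(I-T)^jTg.$$
The $j$-th summand expands into $3^j$ terms. Each is bounded pointwise by $T_+^i|Tg|$ for some $i\le j$. Adding $i$ independent copies of $Y-m$ to $u$ gives a shifted binomial with mean $d/2$ and at most $2d$ trials. By Hoeffding's inequality, it leaves the range above with probability at most $2e^{-3\ell}$. Hence
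$$\mathbf E|g-(I-T)^\ell g|\le5\cdot3^\ell e^{-3\ell}\le e^{-\ell}.$$

Finally, let $G(\theta)=\sum_ug(u)\,\mathrm e(-\theta u)$. Then
$$(I-T)^\ell g(u)=\int_{\mathbb T}(1-\mu(\theta))^\ell\,G(\theta)\,\mathrm e(\theta u)\,d\theta,\qquad\int_{\mathbb T}|G|\le\sqrt{d+1}.$$
Outside $\Theta$ we have $\mu\ge1-\pi^2/100\ge0.9$, so that part contributes at most $10^{-\ell}\sqrt{d+1}\le e^{-\ell}$. The real part of the integral over $\Theta$ is the required mixture. ∎

### 5.2 The Reduction

*Proof of Theorem 1.4.* Take $C=3\kappa+2$ in the statement, so that Proposition 5.1 applies. As in Section 3.4, fix a pair $(\theta,\psi)$ for each edge and apply Lemma 3.2. It remains to generate labeled points for a given pair $(\theta,\psi)$.

Choose $\ell$ disjoint blocks of $m_0=\lfloor d/\ell\rfloor$ coordinates. Let $x_s$ be the indicator of the blocks indexed by the support of $s$. If $x$ has weight $w_r$ in block $r$, put $Z_r=\mathrm e(\theta(m_0-2w_r))$. Then
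$$\mathrm e\big(\theta\,t(x_s,x)\big)=\mathrm e(\theta|x|)\prod_{r:\,s_r=1}Z_r.\tag{6}$$
For a uniform block and $\theta\in\Theta$,
$$|\mathbf EZ_r|=|\cos2\pi\theta|^{m_0}\le e^{-\ell/11}.$$

Given a sample $(a,b)$, draw block $r$ uniformly and accept it with probability $\frac12\big(1+\mathrm{Re}(\overline{Z_r}\,\mathrm e(a_r))\big)$. Repeat until acceptance, for at most $10\ell$ trials. Fill the coordinates outside the blocks uniformly.

Up to total variation $O(e^{-\ell/11})$, the pair formed by $a_r$ and block $r$ has density $1+\mathrm{Re}(\overline{Z_r}\,\mathrm e(a_r))$ relative to the uniform measure. Under this density the block is uniform, and the conditional mean of $\mathrm e(a_r)$ given the block is $Z_r/2$. These pairs are independent over $r$. For an LWE sample, (6) therefore gives
$$\mathbf E\big[\mathrm e(b+\theta|x|)\mid x,s\big]=2^{-k}e^{-2\pi^2\alpha^2}\,\mathrm e\big(\theta\,t(x_s,x)\big).$$

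Output the label $1$ with probability
$$p+\rho W2^ke^{2\pi^2\alpha^2}\cos2\pi(b+\theta|x|+\psi).$$
This lies in $[0,1]$ by the hypothesis on $\rho$. For an LWE sample, the label has conditional mean $p+\rho W\cos2\pi(\theta\,t(x_s,x)+\psi)$. For a null sample, it is an independent $\mathsf{Bernoulli}(p)$ variable.

All errors sum to $O(n^2\ell e^{-\ell/11})=d^{-\omega(1)}$. A test of size $d^{O(1)}$ and advantage $d^{-O(1)}$ would thus give a distinguisher of size $2^{O(k)}$ and advantage $2^{-O(k)}$. This contradicts Assumption B. ∎

## 6 Computational Indistinguishability of Typical Connections

We prove a statement for arbitrary latent spaces. The method is the multi-instance argument for random oracles with advice [Unr07, CGLQ20].

Let $\varphi$ be a symmetric map from pairs of latent points to a finite set of labels. Suppose that $\mathbf P_y[\varphi(x,y)=z]\le\beta$ for every point $x$ and label $z$. Give each label $z$ an independent bit $A(z)\sim\mathsf{Bernoulli}(p)$, and join $i,j$ when $A(\varphi(x_i,x_j))=1$.

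**Theorem 6.1.** Let $S\ge1$. Fix a family of at most $2^S$ algorithms, each making at most $T$ queries to $A$ and otherwise unrestricted. With probability at least $1-2^{-S}$ over $A$, every algorithm in the family has advantage at most
$$17\,n\sqrt{\beta S(T+n^2)}.$$

*Proof.* Put $\eta=n\sqrt{\beta S(T+n^2)}$. We may assume $\eta\le1$. Fix an algorithm, and let $\omega(A)$ be its probability of guessing a uniformly chosen hypothesis. Then $\mathbf E\,\omega(A)^m$ is the probability that it wins $m$ independent rounds played with the same $A$.

Reveal the values of $A$ only when needed, and condition on the earlier rounds. These have revealed a set $\mathcal R$ of at most $(m-1)(T+n^2)$ labels. Run the algorithm on a sample of $\mathsf G(n,p)$, and draw independent latent points.

Call the outcome *bad* if some label $\varphi(x_i,x_j)$ lies in $\mathcal R$, is queried, or equals the label of another pair. This has probability at most
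$$\varepsilon_m=\beta n^2m(T+n^2).$$
If the outcome is not bad, setting $A(\varphi(x_i,x_j))=G_{ij}$ turns the run into a run under $H_1$. The round is therefore won with conditional probability at most $\frac12+\varepsilon_m$. Hence $\mathbf E\,\omega^m\le(\frac12+\varepsilon_m)^m$.

Take $m=\lceil3S/\eta\rceil$, so that $\varepsilon_m\le4\eta$. By Markov's inequality,
$$\mathbf P\big[2\omega>(1+\eta)(1+8\eta)\big]\le(1+\eta)^{-m}\le2^{-3S}.$$
A union bound over the algorithms and their negations completes the proof. ∎

*Proof of Theorem 1.5.* Take $\varphi(x,y)=\{xy^{-1},yx^{-1}\}$, so that $\beta=2/|\mathcal G|$. A circuit with $s$ wires makes at most $s$ queries and is described by $S=O(s\log s)$ bits. ∎

Theorem 6.1 also applies on the sphere, with $\beta=1/N$. There we cut the range of $t$ into $N$ intervals of equal probability and give each interval a random bit.

## 7 Detection

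The two tests below work on both the sphere and the hypercube.

### 7.1 Signed Four-Cycles

The following computation is as in [BB23].

**Proposition 7.1.** The signed 4-cycle count distinguishes the graph with connection $\sigma_\rho$ from $\mathsf G(n,p)$ with advantage $1-O\big(n^{-1}(\rho\lambda(\sigma))^{-8}\big)$.

*Proof.* Sum $\prod_{e\in\mathcal C}(G_e-p)$ over all 4-cycles $\mathcal C$. The mean is $0$ under $H_0$. Under $H_1$ it is $3\binom n4\rho^4$ times the trace of the fourth power of the centered kernel, and this trace is at least $\lambda(\sigma)^4$. Terms on disjoint vertex sets are independent, so the variance is $O(n^7)$ under both hypotheses. Apply Chebyshev's inequality. ∎

### 7.2 Statistical Detection

**Proposition 7.2.** Let $v=\mathbf{Var}\,\sigma>0$. If
$$n\ge\frac{Cd\log(dF/v)}{\rho^2v^2},$$
then the graph with connection $\sigma_\rho$ is at total variation distance $1-O(1/d)$ from $\mathsf G(n,p)$.

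*Proof.* On the sphere, put $\eta=v/(4F)$ and take a net $\mathcal N$ of mesh $\eta/(2\sqrt d)$ and size at most $(C_1\sqrt d/\eta)^d$. On the hypercube, let $\mathcal N$ be the whole space. Define
$$Z=\max_{z\in\mathcal N^n}\sum_{i<j}(G_{ij}-p)\,g(t(z_i,z_j)).$$

Under $H_0$, Hoeffding's inequality and a union bound give
$$\mathbf P\Big[Z\ge\tfrac12\rho v\tbinom n2\Big]\le|\mathcal N|^ne^{-\Omega(\rho^2v^2n^2)}\le e^{-n}.$$

Under $H_1$, let $z_i$ be the net point nearest to $x_i$. On the sphere this changes each $t_{ij}$ by at most $\eta$. Since $w\le1/2$, it changes $g(t_{ij})$ by at most $\eta F=v/4$ in expectation. Each summand therefore has mean at least $\frac34\rho v$, and the sum has variance $O(n^3)$. By Chebyshev's inequality, $Z<\frac12\rho v\binom n2$ with probability $O(1/(n\rho^2v^2))=O(1/d)$. ∎

## 8 Discussion and Future Directions

On the sphere, statistical detection needs only that the connection vary appreciably. Efficient detection in the presence of noise needs a large eigenvalue. Apart from its reliance on LWE, our criterion has two limitations.

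**1. Noise.** A mixture of cosines can simulate a general connection only after it is scaled down by the $L^1$ norm of its Fourier transform. Theorem 1.1 avoids this loss through periodicity.

**Problem 8.1.** Does Theorem 1.2 hold for constant $\rho$, or for $\rho=1$?

**2. Polynomial time.** Our lower bound becomes superpolynomial only when $\lambda(\sigma)\le2^{-(\log d)^C}$. Signed 4-cycles give a polynomial-time test when $\lambda(\sigma)\ge d^{-O(1)}$.

**Problem 8.2.** Does a standard assumption rule out polynomial-time detection whenever $\lambda(\sigma)=d^{-\omega(1)}$?

## References

[BB23] K. Bangachev, G. Bresler. Random algebraic graphs and their convergence to Erdős–Rényi. arXiv:2305.04802.

[BDER16] S. Bubeck, J. Ding, R. Eldan, M. Rácz. Testing for high-dimensional geometry in random graphs. *Random Structures & Algorithms* 49, 2016.

[BHJK25] R.-D. Buhai, J.-T. Hsieh, A. Jain, P. Kothari. The quasi-polynomial low-degree conjecture is false. 2025.

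[BLY26] J. Bok, S. Li, S. H. Yu. Detection of local geometry in random graphs: information-theoretic and computational limits. arXiv:2603.24545.

[BPR12] A. Banerjee, C. Peikert, A. Rosen. Pseudorandom functions and lattices. EUROCRYPT 2012.

[BRST21] J. Bruna, O. Regev, M. J. Song, Y. Tang. Continuous LWE. STOC 2021.

[CGLQ20] K.-M. Chung, S. Guo, Q. Liu, L. Qian. Tight quantum time-space tradeoffs for function inversion. FOCS 2020.

[DMSWX26] H. Du, C. Mao, N. Sun, Y. Wu, J. Xu. Sharp detection thresholds for random geometric graphs with polynomial average degrees. arXiv:2610.08517.

[GVV22] A. Gupte, N. Vafa, V. Vaikuntanathan. Continuous LWE is as hard as LWE & applications to learning Gaussian mixtures. FOCS 2022.

[HMS26] Z. Hunter, A. Milojević, B. Sudakov. Distinguishability threshold for random geometric graphs. arXiv:2607.22480.

[HR65] C. Hobby, J. Rice. A moment problem in $L_1$ approximation. *Proc. Amer. Math. Soc.* 16, 1965.

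[LMSY22] S. Liu, S. Mohanty, T. Schramm, E. Yang. Testing thresholds for high-dimensional sparse random geometric graphs. STOC 2022.

[Luo26] C. Luo. Counterexamples to the Mao–Wu–Xu spectral conjecture and a three-scale boundary for spherical random graphs. arXiv:2609.11662.

[Mic18] D. Micciancio. On the hardness of learning with errors with binary secrets. *Theory of Computing* 14, 2018.

[MWX26] C. Mao, Y. Wu, J. Xu. Random geometric graphs with smooth kernels: sharp detection threshold and a spectral conjecture. arXiv:2602.14998.

[NR99] M. Naor, O. Reingold. Synthesizers and their application to the parallel construction of pseudo-random functions. *J. Comput. System Sci.* 58, 1999.

[Reg09] O. Regev. On lattices, learning with errors, random linear codes, and cryptography. *J. ACM* 56, 2009.

[SOH26] A. Silber, M. Oren-Loberman, W. Huleihel. Testing for a hidden geometry in random graphs. arXiv:2606.16715.

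[SZB21] M. J. Song, I. Zadik, J. Bruna. On the cryptographic hardness of learning single periodic neurons. NeurIPS 2021.

[Unr07] D. Unruh. Random oracles and auxiliary input. CRYPTO 2007.
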